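\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator*{\osc}{osc}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]

\begin{document}

\title{Regularity and irregularity for anisotropic phase problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the exponents $1<p_1\leqslant\dots\leqslant p_n$ for which De Giorgi's theorem holds for functionals of the type
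\[
v\mapsto\int_\Omega F(x,v,Dv)\,dx,\qquad F(x,y,z)\approx\sum_{i=1}^n|z_i|^{p_i},
\]
with measurable dependence on $x$. All bounded quasi-minimizers are locally H\"older continuous if and only if
\[
\frac1{p_1}+\sum_{p_i>p_1}\frac1{p_i}\leqslant 1 .
\]
Whenever this inequality fails, we construct a bounded discontinuous minimizer of the model functional $\int f(x)\sum_i|D_iv|^{p_i}\,dx$ with one scalar coefficient $1\leqslant f\leqslant L$. This occurs in every dimension $n\geqslant2$, with $p_n/p_1$ arbitrarily close to one. The same threshold governs double phase functionals whose second phase acts on only some of the derivatives.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The purpose of this paper is to decide when growth conditions alone force the bounded minimizers of an anisotropic functional to be continuous. The model is
\begin{equation}\label{model}
v\mapsto\int_\Omega f(x)P(Dv)\,dx,\qquad P(z):=\sum_{i=1}^n|z_i|^{p_i},\qquad 1<p_1\leqslant\dots\leqslant p_n<\infty,
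\end{equation}
where $\Omega\subset\R^n$ is open, $n\geqslant2$, and $f$ is measurable with $0<\nu\leqslant f\leqslant L$.

For isotropic energies the question is well understood. If an integrand is comparable to one of the following functions, then bounded minimizers are locally H\"older continuous, whatever the constants of comparison are:
\begin{enumerate}
\item[1.] $p$-growth: $|z|^p$, see \cite{DG,LU,GG};
\item[2.] Orlicz growth: $G(|z|)$, see \cite{Li};
\item[3.] double phase: $|z|^p+a(x)|z|^q$ with $0\leqslant a\in C^{0,\alpha}$ and $q\leqslant p+\alpha$, see \cite{CM1,CM2,BCM};
\item[4.] Orlicz multi-phase: $G(|z|)+\sum_j a_j(x)H_j(|z|)$, under a balance between $H_j/G$ and the modulus of continuity of $a_j$, see Baasandorj and Byun \cite[Section 5]{BB}, and \cite{HHT} for generalized Orlicz growth.
\end{enumerate}
Every phase in this list acts equally in all directions. The other basic family of functionals with nonstandard growth, in which different directions carry different phases, is represented by \eqref{model}.

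For that family, Giaquinta \cite{Gia} and Marcellini \cite{Ma} found unbounded minimizers when the exponents are far apart, and conditions for local boundedness were obtained in \cite{BMS,FS}. When $f\equiv1$ and $p_1\geqslant2$, bounded minimizers are locally Lipschitz by a theorem of Bousquet and Brasco \cite{BoBr}. With measurable coefficients, even the continuity of bounded minimizers has been a long-standing problem; see the discussions in \cite{DGV,LSV}. The closest results known to us are of two kinds. DiBenedetto, Gianazza and Vespri \cite{DGV} proved H\"older continuity when $p_n-p_1$ is small in terms of the other data, including the ellipticity constants. Liskevich and Skrypnik \cite{LS} and Liao, Skrypnik and Vespri \cite{LSV} used parabolic methods for special equations with two exponents, in which one variable enters through the linear term $D_{11}u$.

We shall work with quasi-minimizers in the following sense.

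\begin{defn}\label{def:min}
Let $\Psi:\Omega\times\R^n\to[0,\infty)$ be a Carath\'eodory function and $Q\geqslant1$. A function $u\in W^{1,1}_{\loc}(\Omega)$ with $\Psi(\cdot,Du)\in L^1_{\loc}(\Omega)$ is a \emph{local $Q$-minimizer for $\Psi$} if
\[
\int_{\{\varphi\neq0\}}\Psi(x,Du)\,dx\leqslant Q\int_{\{\varphi\neq0\}}\Psi(x,Du+D\varphi)\,dx
\]
for every $\varphi\in W^{1,1}(\Omega)$ with compact support. If $Q=1$, then $u$ is a \emph{local minimizer}.
\end{defn}

Local minimizers of $\int F(x,v,Dv)\,dx$ with $\nu P(z)\leqslant F(x,y,z)\leqslant LP(z)$ are local $L/\nu$-minimizers for $P$. By Lemma \ref{lem:cal} below, weak solutions with locally finite energy of
\[
\Div \mathcal A(x,u,Du)=0,\qquad \mathcal A(x,y,z)\cdot z\geqslant\nu P(z),\qquad|\mathcal A_i(x,y,z)|\leqslant LP(z)^{1-1/p_i},
\]
are local $Q$-minimizers for $P$ as well.

The answer depends on the single number
\begin{equation}\label{s}
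\s:=\frac1{p_1}+\sum_{\{i\,:\,p_i>p_1\}}\frac1{p_i}.
\end{equation}
The smallest exponent is counted once, and all the others are counted with multiplicity. Our main results are the following.

\begin{thm}[H\"older continuity]\label{thm:reg}
Assume $\s\leqslant1$, and let $u\in L^\infty_{\loc}(\Omega)$ be a local $Q$-minimizer for $P$. Then $u\in C^{0,\gamma}_{\loc}(\Omega)$ for some $\gamma\equiv\gamma(n,p_1,\dots,p_n,Q)\in(0,1)$. More precisely, let $R,M>0$ and
\begin{equation}\label{box}
B=x_0+\prod_{i=1}^n(-\rho_i,\rho_i)\Subset\Omega,\qquad\rho_i=M\Big(\frac RM\Big)^{p_1/p_i}.
\end{equation}
If $\osc_Bu\leqslant2M$, then on the concentric boxes $rB$ we have
\begin{equation}\label{decay}
\osc_{rB}u\leqslant cMr^\gamma\qquad(0<r\leqslant1),
\end{equation}
where $c$ has the same dependence as $\gamma$.
\end{thm}

\begin{thm}[Discontinuous minimizers]\label{thm:irr}
Assume $\s>1$. There exist $L\equiv L(n,p_1,\dots,p_n)$, a measurable function $f:\R^n\to[1,L]$, and a local minimizer $U\in L^\infty(\R^n)$ of \eqref{model} in $\R^n$ whose essential oscillation in every neighborhood of the origin is at least $1$.
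\end{thm}

\begin{cor}\label{cor}
The following statements are equivalent.
\begin{enumerate}
\item[1.] $\s\leqslant1$.
\item[2.] For every $Q$, all bounded local $Q$-minimizers for $P$ are locally H\"older continuous.
\item[3.] For every measurable $f$ between two positive constants, all bounded local minimizers of \eqref{model} are continuous.
\item[4.] For every such $f$, all bounded local minimizers of \eqref{model} in $\R^n$ are constant.
\end{enumerate}
\end{cor}

Let us look at some special cases. If all exponents agree, then $\s=1/p_1<1$, and Theorem \ref{thm:reg} is the classical result. If $p_1=\dots=p_{n-1}=p<p_n=q$, as in \cite{Gia,Ma}, the condition is $1/p+1/q\leqslant1$. It holds for all $q$ and $n$ when $p\geqslant2$, and the examples of \cite{Gia,Ma} show that boundedness has to be assumed. If $p_1<p_2$, the condition is $\sum_i1/p_i\leqslant1$, so continuity fails everywhere beyond the borderline case of the anisotropic Morrey embedding.

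In particular, the size of the gap $p_n/p_1$ does not decide the question. In $\R^3$, De Giorgi's theorem holds for the exponents $(2,2,q)$ with any $q\geqslant2$, and it fails for $(2,2+\varepsilon,2+\varepsilon)$ with any $\varepsilon\in(0,2)$. This agrees with \cite{DGV}, since $L$ depends on the exponents, and with \cite{LS,LSV}, since $f$ multiplies every term. Unlike the double phase examples of \cite{Zh,ELM,BDS}, ours do not come from a Lavrentiev gap: mollifications converge locally in the energy \eqref{model}.

The same threshold appears for phase problems. In Theorem \ref{thm:dp} we consider $|z|^p+a(x)|z''|^q$, where $z''$ consists of $m<n$ components of $z$, $a\in C^{0,\alpha}$ and $q\leqslant p+\alpha$. We show that the H\"older continuity theorem of \cite{CM2,BB} extends to this setting exactly when $1/p+m/q\leqslant1$.

We now describe the proofs. The difficulty in De Giorgi's method is that a box fits the anisotropy at only one level of the solution, whereas the method needs many levels. We use a different box at each level. All these boxes share one slice, spanned by the directions with the smallest exponent, and we measure level sets on that slice. The condition $\s\leqslant1$ prevents the trace on the slice from jumping. Running De Giorgi's argument on a trace is reminiscent of Caffarelli and Vasseur \cite{CV}, and the absence of jumps at a critical fractional order is a known principle \cite{Br}.

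For $\s>1$ we write down a bounded function which is invariant under the anisotropic dilations, together with a divergence-free field which shows that it is a quasi-minimizer. For the exponents $(2,4,\dots,4)$ and $n\geqslant4$ the function is
\[
u(x)=\frac{2x_1}{|x''|^2+\sqrt{|x''|^4+4x_1^2}},\qquad x''=(x_2,\dots,x_n).
\]
Near the $x_1$-axis, $1-|u|$ has the homogeneities of the examples in \cite{Gia,Ma}. A related phenomenon for linear equations, namely H\"older exponents which are exponentially small in terms of the ellipticity, was found by Guerra \cite{Gu}. We then perturb $u$ into an exact solution with a scalar coefficient. This step uses the Baire category form of convex integration \cite{DM,Ki,DS}, which was applied to isotropic linear equations in \cite{AFS}. The idea that scalar coefficients can imitate matrix coefficients goes back to Marino and Spagnolo \cite{MS}.

The paper is organized as follows. Section \ref{sec:2} fixes the notation. Sections \ref{sec:3} and \ref{sec:4} contain the inequalities on slices and the reduction of oscillation, and Theorem \ref{thm:reg} is proved in Section \ref{sec:5}. Sections \ref{sec:6} and \ref{sec:7} contain the explicit example and the perturbation argument, and Theorem \ref{thm:irr} is proved in Section \ref{sec:8}. Section \ref{sec:9} treats directional double phase problems.

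\section{Notations and preliminaries}\label{sec:2}

We write $p:=p_1$ and $q:=p_n$, and we let $k$ be the number of indices with $p_i=p$. Points are split as $x=(x',x'')\in\R^k\times\R^{n-k}$. We set
\[
b_i:=1-\frac p{p_i},\qquad\theta:=\sum_{i>k}\frac1{p_i}.
\]
Thus $b_i=0$ for $i\leqslant k$, $0<b_i<1$ for $i>k$, and $\s=1/p+\theta$. Boxes and cubes have sides parallel to the axes, and $\tau B$ is the box concentric with $B$ whose sides are multiplied by $\tau$. Suprema, infima and oscillations are essential ones. The letter $c$ denotes a positive constant which may change from line to line and may always depend on $n$ and the exponents.

We recall three standard lemmas, see \cite[Chapters 6 and 7]{Giu} and \cite[Chapter 2]{LU}.

\begin{lem}\label{lem:hole}
Let $g\geqslant0$ be bounded on $[\tau,\tau']$, and let $\vartheta\in(0,1)$ and $C\geqslant0$. If $g(\tau_1)\leqslant\vartheta g(\tau_2)+C(\tau_2-\tau_1)^{-q}$ for $\tau\leqslant\tau_1<\tau_2\leqslant\tau'$, then $g(\tau)\leqslant c(\vartheta,q)C(\tau'-\tau)^{-q}$.
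\end{lem}

\begin{lem}\label{lem:fast}
Let $\mu_j\geqslant0$ satisfy $\mu_{j+1}\leqslant C^{j+1}\mu_j^{1+\varepsilon}$, where $C>1$ and $\varepsilon>0$. If $\mu_0$ is small enough in terms of $C$ and $\varepsilon$, then $\mu_j\to0$.
\end{lem}

\begin{lem}\label{lem:iso}
Let $K\subset\R^d$ be a cube, $d\geqslant1$, $w\in W^{1,1}(K)$ and $l<h$. If $|\{w\leqslant l\}|>0$, then
\[
(h-l)\,|\{w\leqslant l\}|^{1-1/d}\,|\{w\geqslant h\}|\leqslant c(d)|K|\int_{\{l<w<h\}}|Dw|\,dx.
\]
\end{lem}

The next lemma is the usual way of recognizing a quasi-minimizer \cite{GG}.

\begin{lem}\label{lem:cal}
Let $\Psi(x,z)\geqslant\nu P(z)$, and let $u\in W^{1,1}_{\loc}(\Omega)$ satisfy $\Psi(\cdot,Du)\in L^1_{\loc}(\Omega)$. Suppose that a measurable field $\sigma$ is divergence-free in the sense of distributions and that
\[
\sigma\cdot Du\geqslant\nu\Psi(x,Du),\qquad|\sigma_i|\leqslant L\Psi(x,Du)^{1-1/p_i}.
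\]
Then $u$ is a local $Q$-minimizer for $\Psi$, with $Q$ depending only on $n,\nu,L$ and the exponents.
\end{lem}

\begin{proof}
We may assume that the right-hand side in Definition \ref{def:min} is finite. Then $D_i\varphi\in L^{p_i}$, and mollifying $\varphi$ gives $\int\sigma\cdot D\varphi\,dx=0$. Put $S=\{\varphi\neq0\}$. Since $D\varphi=0$ a.e.\ outside $S$, Young's inequality yields
\[
\nu\int_S\Psi(x,Du)\,dx\leqslant\int_S\sigma\cdot(Du+D\varphi)\,dx\leqslant\frac\nu2\int_S\Psi(x,Du)\,dx+c\int_SP(Du+D\varphi)\,dx.\qedhere
\]
\end{proof}

\section{Sobolev type inequalities on slices}\label{sec:3}

For $0<t\leqslant1$ we put
\[
X:=\big(-\tfrac12,\tfrac12\big)^k,\qquad Y_t:=\prod_{i>k}\big(-\tfrac12t^{1/p_i},\tfrac12t^{1/p_i}\big),
\]
so that $|X|=1$ and $|Y_t|=t^\theta$. We begin with the anisotropic Morrey inequality in the variables $x''$.

\begin{lem}\label{lem:morrey}
Assume $k<n$ and $\theta<1$. Let $w\in W^{1,1}(X\times Y_1)$ with $P(Dw)$ integrable. Then $w(x',\cdot)$ has a continuous representative for a.e.\ $x'\in X$, and for $\varepsilon,t\in(0,1)$,
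\begin{equation}\label{morrey}
\Big|\Big\{x'\in X:\osc_{Y_t}w(x',\cdot)>\varepsilon\Big\}\Big|\leqslant c\,\varepsilon^{-q}\,t^{1-\theta}\int_{X\times Y_t}P(Dw)\,dx.
\end{equation}
\end{lem}

\begin{proof}
Let $g$ be smooth on $\overline{Y_t}$ and put $G=\int_{Y_t}\sum_{i>k}|D_ig|^{p_i}\,dx''$. If $Y\subset Y_t$ is a translate of $Y_\tau$, the inequalities of Poincar\'e and H\"older give
\[
\fint_Y|g-(g)_Y|\,dx''\leqslant c\sum_{i>k}\tau^{1/p_i}\fint_Y|D_ig|\,dx''\leqslant c\sum_{i>k}(\tau^{1-\theta}G)^{1/p_i},
\]
where $(g)_Y$ is the average. Each point of $Y_t$ lies in a nested sequence of such boxes with $\tau=2^{-j}t$, $j\geqslant0$. Summing over $j$, we get
\[
\sup_{Y_t}|g-(g)_{Y_t}|\leqslant c\sum_{i>k}(t^{1-\theta}G)^{1/p_i}.
\]
For a.e.\ $x'$ we apply this to mollifications of $w(x',\cdot)$ and to their differences. It follows that $w(x',\cdot)$ is continuous and obeys the same bound. If its oscillation on $Y_t$ exceeds $\varepsilon$, then $t^{1-\theta}G\geqslant\varepsilon^q/c$. Chebyshev's inequality now gives \eqref{morrey}.
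\end{proof}

We call $w^0(x'):=w(x',0)$ the \emph{trace} of $w$. Taking the trace commutes with truncations and is unaffected by rescaling the variables $x''$. If $k=n$, we identify $X\times Y_1$ with $X$ and put $w^0:=w$.

\begin{lem}[Intermediate values on a slice]\label{lem:ivl}
Assume $\s\leqslant1$. For all $C,\nu>0$ there is $\mu>0$, depending only on $C,\nu,n$ and the exponents, with the following property. If $w\in W^{1,1}(X\times Y_1)$ satisfies $0\leqslant w\leqslant1$ and
\[
\int_{X\times Y_1}P(Dw)\,dx\leqslant C,\qquad|\{w^0=0\}|\geqslant\nu,\qquad|\{w^0=1\}|\geqslant\nu,
\]
then $|\{0<w^0<1\}|\geqslant\mu$.
\end{lem}

\begin{proof}
For $k=n$ this follows from Lemma \ref{lem:iso} and H\"older's inequality. Let $k<n$, and suppose that functions $w_j$ satisfy the assumptions while $|\{0<w_j^0<1\}|\to0$. Along a subsequence, $w_j\to w$ in $L^1$ and $D_iw_j\rightharpoonup D_iw$ in $L^{p_i}$. Put
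\[
w^t(x'):=\fint_{Y_t}w(x',x'')\,dx'',\qquad I_t:=\int_{X\times Y_t}P(Dw)\,dx,
\]
and define $w_j^t$ in the same way. For fixed $t$ we have $w_j^t\to w^t$ in $L^1(X)$. By \eqref{morrey}, each of $|w_j^t-w_j^0|$ and $|w^t-w^0|$ exceeds $\varepsilon$ only on a set of measure at most $cC\varepsilon^{-q}t^{1-\theta}$. Hence $w_j^0\to w^0$ in measure. So $w^0$ takes only the values $0$ and $1$, each on a set of measure at least $\nu$.

We use \eqref{morrey} again with $\varepsilon=1/3$. For small $t$, both $\{w^t\leqslant1/3\}$ and $\{w^t\geqslant2/3\}$ have measure at least $\nu/2$, and the set $S_t=\{1/3<w^t<2/3\}$ satisfies $|S_t|\leqslant ct^{1-\theta}I_t$. Jensen's inequality gives $\int_X|Dw^t|^p\,dx'\leqslant ct^{-\theta}I_t$. By Lemma \ref{lem:iso} in $X$ and H\"older's inequality,
\[
\frac1{c(\nu)}\leqslant\int_{S_t}|Dw^t|\,dx'\leqslant c\,(t^{-\theta}I_t)^{1/p}(t^{1-\theta}I_t)^{1-1/p}=c\,t^{1-\s}I_t .
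\]
This is impossible as $t\to0$, because $\s\leqslant1$ and $I_t\to0$.
\end{proof}

\section{Basic regularity results}\label{sec:4}

\subsection{Caccioppoli inequality}
In this subsection $\Psi(x,z)$ is convex in $z$, and it is a nondecreasing function of $|z_1|,\dots,|z_n|$. We also assume that $\Psi(x,0)=0$ and $\Psi(x,tz)\leqslant t^q\Psi(x,z)$ for $t\geqslant1$. This covers $P$ and the integrands of Section \ref{sec:9}.

\begin{lem}\label{lem:cacc}
Let $v$ be a local $Q$-minimizer for $\Psi$ which is nonnegative in a box $B\Subset\Omega$ with half-sides $\rho_1,\dots,\rho_n$. For $0<h\leqslant s$ and $0<\tau<\tau'\leqslant1$,
\[
\int_{\tau B\cap\{v<h\}}\Psi(x,Dv)\,dx\leqslant\frac{c(q,Q)}{(\tau'-\tau)^q}\,\sup_{x\in B}\Psi\Big(x,\Big(\frac s{\rho_1},\dots,\frac s{\rho_n}\Big)\Big)\,|\tau'B\cap\{v<h\}|.
\]
\end{lem}

\begin{proof}
Denote the left-hand side by $g(\tau)$ and the supremum by $S$. For $\tau\leqslant\tau_1<\tau_2\leqslant\tau'$ take a Lipschitz function $0\leqslant\chi\leqslant1$ which equals $1$ in $\tau_1B$, vanishes outside $\tau_2B$, and satisfies $|D_i\chi|\leqslant1/((\tau_2-\tau_1)\rho_i)$. We test with $\varphi=\chi(h-v)_+$. On $\{\varphi\neq0\}$ we have $Dv+D\varphi=(1-\chi)Dv+(h-v)D\chi$ and $0<h-v\leqslant s$. Therefore
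\[
g(\tau_1)\leqslant2^qQ\Big(g(\tau_2)-g(\tau_1)+\frac{S\,|\tau'B\cap\{v<h\}|}{(\tau_2-\tau_1)^q}\Big).
\]
Add $2^qQg(\tau_1)$ to both sides and apply Lemma \ref{lem:hole}.
\end{proof}

\subsection{Reduction of oscillation}
The box adapted to the level $s\in(0,1]$ is
\[
K_s:=\prod_{i=1}^n(-s^{b_i},s^{b_i}).
\]
Note that $sK_1\subset K_s\subset K_1$ and $\frac12K_1=X\times Y_1$. All the boxes $K_s$ contain the slice $(-1,1)^k\times\{0\}$.

\begin{lem}\label{lem:osc}
Assume $\s\leqslant1$ and let $C_0\geqslant1$. There is $\delta\equiv\delta(n,p_1,\dots,p_n,C_0)\in(0,1)$ with the following property. Let $v\in W^{1,1}(K_1)$ satisfy $0\leqslant v\leqslant2$ and $P(Dv)\in L^1(K_1)$. Suppose that
\begin{equation}\label{DG}
\int_{\tau K_s\cap\{v<h\}}P(Dv)\,dx\leqslant\frac{C_0\,s^p}{(\tau'-\tau)^{C_0}}\,|\tau'K_s\cap\{v<h\}|
\end{equation}
whenever $\delta\leqslant s\leqslant1$, $0<h\leqslant s$ and $0<\tau<\tau'\leqslant1$, and that the same holds for $2-v$. Then
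\[
\osc_{\frac14K_\delta}v\leqslant2-\frac\delta2 .
\]
\end{lem}

\begin{proof}
Replacing $v$ by $2-v$ if necessary, we may assume $|\{x'\in X:v^0\geqslant1\}|\geqslant1/2$. For $x\in K_1$ put
\[
v_s(x):=s^{-1}v(s^{b_1}x_1,\dots,s^{b_n}x_n).
\]
The trace of $v_s$ is $v^0/s$. Since $(b_i-1)p_i=-p$ for all $i$, inequality \eqref{DG} becomes
\begin{equation}\label{DGs}
\int_{\tau K_1\cap\{v_s<h\}}P(Dv_s)\,dx\leqslant\frac{C_0}{(\tau'-\tau)^{C_0}}\,|\tau'K_1\cap\{v_s<h\}|\qquad(0<h\leqslant1).
\end{equation}
All constants below depend only on $n$, $C_0$ and the exponents. The number $\delta$ is chosen last, and only levels $s\geqslant\delta$ are used.

\textbf{Step 1: Critical density.} There is $\nu\in(0,1/2)$ such that
\begin{equation}\label{crit}
|\tfrac12K_1\cap\{v_s<1\}|\leqslant2\nu\quad\Longrightarrow\quad v_s\geqslant\tfrac12\ \text{ a.e.\ in }\tfrac14K_1 .
\end{equation}
Indeed, let $\tau_j=\frac14+2^{-j-2}$, $h_j=\frac12+2^{-j-1}$ and $\mu_j=|\tau_jK_1\cap\{v_s<h_j\}|$. If $\nu$ is small, the set $\{v_s\geqslant h_j\}$ fills at least half of $\tau_{j+1}K_1$. Lemma \ref{lem:iso}, the inequality $|z|\leqslant n+P(z)$ and \eqref{DGs} give
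\[
2^{-j-2}\mu_{j+1}^{1-1/n}\leqslant c\int_{\tau_{j+1}K_1\cap\{v_s<h_j\}}|Dv_s|\,dx\leqslant c\,2^{jC_0}\mu_j .
\]
Now \eqref{crit} follows from Lemma \ref{lem:fast}.

\textbf{Step 2: Shrinking on the slice.} There is an integer $J\geqslant1$ such that
\begin{equation}\label{shrink}
|\{x'\in X:v^0\leqslant2^{-J}\}|<\nu .
\end{equation}
Suppose that this fails for a given $J$. For $s=2^{-j}$ with $0\leqslant j<J$, consider $w=\min\{(2v_s-1)_+,1\}$. By \eqref{DGs}, $\int_{X\times Y_1}P(Dw)\,dx\leqslant c$. Moreover, $w^0=1$ where $v^0\geqslant1$, and $w^0=0$ where $v^0\leqslant2^{-J}$. Lemma \ref{lem:ivl} gives
\[
|\{x'\in X:2^{-j-1}<v^0<2^{-j}\}|\geqslant\mu,
\]
with $\mu$ independent of $j$ and $J$. These sets are disjoint, so $J\mu\leqslant1$. Thus \eqref{shrink} holds once we fix $J>1/\mu$.

\textbf{Step 3: From the slice to a box.} If $k=n$, take $\delta=2^{-J}$. Then \eqref{shrink} gives the hypothesis of \eqref{crit} for $s=\delta$.

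If $k<n$, put $s_*=2^{-J}$ and $w=\min\{v_{s_*},1\}$. By \eqref{DGs} and \eqref{morrey} we can fix $t\in(0,1)$, independent of $v$, such that $\osc_{Y_t}w(x',\cdot)\leqslant1/2$ outside a set of measure at most $\nu$. In view of \eqref{shrink}, we have $v_{s_*}(x',\cdot)\geqslant1/2$ on $Y_t$ for all $x'\in X$ outside a set of measure at most $2\nu$. Choose $\eta\in(0,1/2]$ with $\eta^{b_i}\leqslant t^{1/p_i}$ for all $i>k$, and put $\delta=\eta s_*$. For those $x'$ we get $v_\delta(x',\cdot)\geqslant1$ on $Y_1$. So the hypothesis of \eqref{crit} again holds for $s=\delta$.

In both cases $v\geqslant\delta/2$ a.e.\ in $\frac14K_\delta$, which proves the lemma.
\end{proof}

\section{Proof of Theorem \ref{thm:reg}}\label{sec:5}

Write $B(R,M)$ for the box $B$ in \eqref{box}. Its half-sides are $\rho_i=R^{1-b_i}M^{b_i}$. Assume $\osc_Bu\leqslant2M$ and set
\[
v(x):=\frac1M\Big(u\big(x_0+(\rho_1x_1,\dots,\rho_nx_n)\big)-\inf_Bu\Big).
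\]
The number $(\rho_i/M)^{p_i}=(R/M)^p$ does not depend on $i$. Hence $v$ and $2-v$ are local $Q$-minimizers for $P$ in a neighborhood of $\overline{K_1}$, and they are nonnegative in $K_1$. Since $P(s^{1-b_1},\dots,s^{1-b_n})=ns^p$, Lemma \ref{lem:cacc} applied in $K_s$ gives \eqref{DG} for all $s\in(0,1]$, with $C_0\equiv C_0(n,q,Q)$. By Lemma \ref{lem:osc}, with $\varepsilon=\delta/4$,
\[
\osc_{\varepsilon B(R,M)}u\leqslant2(1-\varepsilon)M .
\]

Put $\vartheta=\varepsilon^{q/p}$. Since $1-b_i\geqslant p/q$ and $\vartheta<1-\varepsilon$, we have
\[
\vartheta B(R,M)\subset B(\vartheta R,(1-\varepsilon)M)\subset\varepsilon B(R,M).
\]
The argument can therefore be repeated with $(\vartheta R,(1-\varepsilon)M)$ in place of $(R,M)$. By induction,
\[
\osc_{\vartheta^jB(R,M)}u\leqslant2(1-\varepsilon)^jM\qquad(j\geqslant0).
\]
This is \eqref{decay} with $\gamma=\log(1-\varepsilon)/\log\vartheta$. As $u$ is locally bounded, the same $M$ and $R$ can be used for all $x_0$ in a compact subset of $\Omega$. Hence $u\in C^{0,\gamma}_{\loc}(\Omega)$.\qed

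\section{A discontinuous quasi-minimizer}\label{sec:6}

In this section $k=1$ and $\s>1$. We denote by $\Gamma=\{x''=0\}$ the $x_1$-axis.

\begin{lem}\label{lem:ex}
There exist smooth functions $u:\R^n\setminus\Gamma\to(-1,1)$ and $E:\R^n\setminus\Gamma\to(0,\infty)$, and a smooth field $\sigma:\R^n\setminus\Gamma\to\R^n$, with the following properties.
\begin{enumerate}
\item[1.] $E\in L^1_{\loc}(\R^n)$, $u\in W^{1,1}_{\loc}(\R^n)$, and $\Div\sigma=0$ in the sense of distributions on $\R^n$.
\item[2.] In $\R^n\setminus\Gamma$ we have, for all $i$,
\begin{equation}\label{ex}
|D_iu|\leqslant cE^{1/p_i},\quad|\sigma_i|\leqslant cE^{1-1/p_i},\quad\sigma\cdot Du\geqslant\frac Ec,\quad D_1u\geqslant\frac{E^{1/p}}c,\quad\sigma_1\geqslant0 .
\end{equation}
\item[3.] The oscillation of $u$ in every neighborhood of the origin equals $2$.
\end{enumerate}
\end{lem}

\begin{proof}
All sums and products in this proof run over $i=2,\dots,n$.

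\textbf{Step 1: Coordinates.} Let $\lambda>0$, $\tau\in(-1,1)$ and $\omega=(\omega_2,\dots,\omega_n)\in S^{n-2}$, where $S^0=\{\pm1\}$ carries the counting measure. Put
\[
s=1-\tau^2,\qquad\ell_i=\lambda^{1-b_i}s^{b_i},\qquad\Xi(\lambda,\tau,\omega)=(\lambda\tau,\ell_2\omega_2,\dots,\ell_n\omega_n).
\]
The map $\Xi$ is a bijection onto $\R^n\setminus\Gamma$. Indeed, for $x\notin\Gamma$ the equation $\Xi=x$ amounts to finding $\lambda>|x_1|$ with
\[
\sum x_i^2\,\lambda^{-2(1-b_i)}\big(1-x_1^2/\lambda^2\big)^{-2b_i}=1,
\]
and the left-hand side decreases strictly from $+\infty$ to $0$. By considering the cases $|\tau|\geqslant1/2$ and $|\tau|<1/2$, we also see that $\lambda$ is bounded on bounded sets of $x$.

Put $\bar b=\sum b_i\omega_i^2$ and $\kappa=(1-\bar b)s+2\bar b\tau^2$. Since $0<b_i<1$ for $i\geqslant2$ and $s+\tau^2=1$,
\begin{equation}\label{kappa}
1/c\leqslant\kappa\leqslant2 .
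\end{equation}
This is where the strict inequalities $p_i>p$ are essential. We have
\[
\partial_\lambda\Xi=\Big(\tau,\Big(\frac{(1-b_i)\ell_i\omega_i}\lambda\Big)_{i\geqslant2}\Big),\qquad\partial_\tau\Xi=\Big(\lambda,\Big(-\frac{2\tau b_i\ell_i\omega_i}s\Big)_{i\geqslant2}\Big).
\]
To compute the Jacobian, divide the $i$-th row by $\ell_i$ for $i\geqslant2$. The derivatives along the sphere then form an orthonormal basis of $\{0\}\times\omega^\perp$. The components of the two remaining columns along $e_1$ and $(0,\omega)$ are $(\tau,(1-\bar b)/\lambda)$ and $(\lambda,-2\tau\bar b/s)$, and their determinant is $-\kappa/s$. Thus $\Xi$ is a diffeomorphism, and
\[
dx=\mathcal J\,d\lambda\,d\tau\,d\omega,\qquad\mathcal J=\frac\kappa s\prod\ell_i .
\]

\textbf{Step 2: The function.} Define $u:=\tau$ and $E:=(s/\lambda)^p$, so that $s/\ell_i=E^{1/p_i}$. Then
\begin{equation}\label{Du}
D_1u=\frac{1-\bar b}\kappa E^{1/p},\qquad D_iu=-\frac{\tau\omega_i}\kappa E^{1/p_i}\quad(i\geqslant2).
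\end{equation}
Indeed, this vector has scalar product $1$ with $\partial_\tau\Xi$, and it is orthogonal to $\partial_\lambda\Xi$ and to the derivatives of $\Xi$ along the sphere. Set
\[
\beta:=1-p+\sum(1-b_i)=p(\s-1)>0,\qquad\mu:=p-1+\sum b_i>0 .
\]
Then $E\mathcal J=\kappa\lambda^{\beta-1}s^\mu$, so $E\in L^1_{\loc}(\R^n)$. Almost every line parallel to a coordinate axis misses $\Gamma$, except for the lines parallel to $e_2$ when $n=2$. Along those with $x_1\neq0$, the function $u$ extends continuously across $\Gamma$ with the value $\operatorname{sign}x_1$. Hence $u\in W^{1,1}_{\loc}(\R^n)$ by \eqref{Du}. Property 3 holds because $\Xi(\lambda,\tau,\omega)\to0$ as $\lambda\to0$ for every $\tau$.

\textbf{Step 3: The field.} With the stream function $\psi:=\lambda^\beta s^\mu$, define
\[
\sigma:=\frac1{\mathcal J}\big(\psi_\lambda\,\partial_\tau\Xi-\psi_\tau\,\partial_\lambda\Xi\big)=\frac E\kappa\Big(\beta\,\partial_\tau\Xi+\frac{2\mu\tau\lambda}s\,\partial_\lambda\Xi\Big).
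\]
Then $\sigma\cdot Du=\beta E/\kappa$, and
\[
\sigma_1=\frac{\beta s+2\mu\tau^2}\kappa E^{1-1/p},\qquad\sigma_i=\frac{2\tau\omega_i\big(\mu(1-b_i)-\beta b_i\big)}\kappa E^{1-1/p_i}\quad(i\geqslant2).
\]
Together with \eqref{kappa} and \eqref{Du}, this proves \eqref{ex}. In particular $\sigma\in L^1_{\loc}(\R^n)$.

Finally, let $\varphi\in C_c^\infty(\R^n)$ and $\tilde\varphi=\varphi\circ\Xi$. Choose $\lambda_0$ such that $\tilde\varphi=0$ for $\lambda\geqslant\lambda_0$. Then
\[
\int_{\R^n}\sigma\cdot D\varphi\,dx=\int_{S^{n-2}}\int_{-1}^1\int_0^{\lambda_0}\big[\partial_\tau(\psi_\lambda\tilde\varphi)-\partial_\lambda(\psi_\tau\tilde\varphi)\big]\,d\lambda\,d\tau\,d\omega .
\]
For fixed $\omega$, the integral over $\{\varepsilon<\lambda<\lambda_0,\ |\tau|<1-\varepsilon\}$ reduces to boundary terms. They are bounded by $2\|\varphi\|_\infty(\lambda_0^\beta(2\varepsilon)^\mu+\varepsilon^\beta)$, which tends to zero with $\varepsilon$. Hence $\Div\sigma=0$ in $\R^n$.
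\end{proof}

By Lemma \ref{lem:cal}, $u$ is a bounded discontinuous local $Q$-minimizer for $P$. However, $\sigma$ is not parallel to $D_zP(Du)$. The next section removes this defect.

\section{Approximation by exact solutions}\label{sec:7}

Put $A(z):=D_zP(z)=(p_i|z_i|^{p_i-2}z_i)_i$. A \emph{state} is a pair $w=(z,\sigma)\in\R^n\times\R^n$. Two states $w^1=(z^1,\sigma^1)$ and $w^2=(z^2,\sigma^2)$ are \emph{compatible} if
\[
(z^1-z^2)\cdot(\sigma^1-\sigma^2)=0 .
\]
We first show that every state with $z\cdot\sigma>0$ splits, in two stable steps, into states of the form $(z,fA(z))$.

\begin{lem}\label{lem:hull}
Let $\mathcal C$ be a compact subset of $\{z\cdot\sigma>0\}$. There exist $M>1$ and bounded open sets $\U\subset\OO\subset\R^{2n}$ with $\mathcal C\subset\OO$ such that, with
\[
\K:=\{(z,fA(z)):|z|\leqslant M,\ 1/M\leqslant f\leqslant M\},
\]
the following hold:
\begin{enumerate}
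\item[(i)] every point of $\U$ lies on an open segment contained in $\U$ whose endpoints are compatible and belong to $\K$;
\item[(ii)] every point of $\OO$ lies on a closed, possibly degenerate, segment contained in $\OO$ whose endpoints are compatible and belong to $\U$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\R^n_*$ be the set of vectors with no zero component. The map $A$ is a homeomorphism of $\R^n$ which preserves $\R^n_*$. On $\R^n_*$ it is smooth, and $DA$ is diagonal and positive definite.

\textbf{Step 1: The sets.} For $z^1,z^2\in\R^n_*$ and $f_1,f_2\in\R$ write $\sigma^j=f_jA(z^j)$, $w^j=(z^j,\sigma^j)$ and $H_j=f_jDA(z^j)$. We call the quadruple $(z^1,z^2,f_1,f_2)$ \emph{regular} if the linear system
\begin{equation}\label{lin}
(H_1-H_2)h+bA(z^1)=0,\qquad h\cdot\big(\sigma^1-\sigma^2+H_2(z^1-z^2)\big)=0
\end{equation}
has only the trivial solution $(h,b)\in\R^n\times\R$. This is an open condition. For $t\in(0,1)$ consider the map
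\[
\Pi_{t,f_2}(z^1,z^2,f_1):=\big(tw^1+(1-t)w^2,\ (z^1-z^2)\cdot(\sigma^1-\sigma^2)\big)\in\R^{2n+1}.
\]
At a regular quadruple its differential is invertible for every $t\in(0,1)$. To see this, let $(\dot z^1,\dot z^2,\dot f_1)$ lie in the kernel. Then $\dot z^1=(1-t)h$ and $\dot z^2=-th$ for some $h$. Hence $\dot\sigma^2=-tH_2h$, and therefore $\dot\sigma^1=(1-t)H_2h$. Since also $\dot\sigma^1=H_1\dot z^1+\dot f_1A(z^1)$, we obtain the first equation in \eqref{lin} with $b=\dot f_1/(1-t)$. The last component of $\Pi_{t,f_2}$ gives the second equation.

Let $\U_M$ be the set of all points $tw^1+(1-t)w^2$, where $0<t<1$, the quadruple is regular, $w^1$ and $w^2$ are compatible, $|z^j|<M$ and $1/M<f_j<M$. By the inverse function theorem, $\U_M$ is open. Let $\OO_M$ be the union of all closed segments with compatible endpoints in $\U_M$. It is open, because a common translation of the endpoints preserves compatibility. These sets are bounded, increase with $M$, and satisfy (i) and (ii). By compactness, it remains to show that each state $(z,\sigma)$ with $z\cdot\sigma>0$ belongs to some $\OO_M$.

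\textbf{Step 2: Covering.} Suppose first that $z,\sigma\in\R^n_*$. The function $r\mapsto\sigma\cdot A^{-1}(r\sigma)$ increases continuously from $0$ to $\infty$ on $(0,\infty)$. Choose $r$ such that $z^1:=A^{-1}(r\sigma)$ satisfies $\sigma\cdot z^1=\sigma\cdot z$. Choose $t\in(0,1)$ so small that $z^2:=(z-tz^1)/(1-t)$ lies in $\R^n_*$, and put $f_1=1/(tr)$ and $f_2=0$. Then
\[
\Pi_{t,0}(z^1,z^2,f_1)=(z,\sigma,0).
\]
This quadruple is regular. Indeed, \eqref{lin} gives $h=-bH_1^{-1}A(z^1)$ and $b\,A(z^1)\cdot H_1^{-1}A(z^1)=0$, so $b=0$ and $h=0$. By the implicit function theorem, the equation $\Pi_{t,f_2}=(z,\sigma,0)$ has a nearby regular solution for small $f_2>0$. Thus $(z,\sigma)\in\U_M$ for large $M$.

In general, let $\zeta=(1,\dots,1)$ and $\xi=(1,\dots,1,1-n)$, so that $\zeta\cdot\xi=0$. For small $\varepsilon>0$ the two states $(z,\sigma)\pm\varepsilon(\zeta,\xi)$ are compatible and fall under the previous case. Hence $(z,\sigma)\in\OO_M$ for large $M$.
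\end{proof}

The next two lemmas follow the standard scheme of \cite{DM,Ki,DS}. We include the proofs for completeness. For an open cube $O$, let $\mathcal V(O)$ be the space of pairs $(D\varphi,\eta)$ with $\varphi\in C_c^\infty(O)$, $\eta\in C_c^\infty(O;\R^n)$ and $\Div\eta=0$. Every element of $\mathcal V(O)$ has mean zero.

\begin{lem}\label{lem:lam}
Let $w^1,w^2$ be compatible, $w=tw^1+(1-t)w^2$ with $t\in[0,1]$, and $\varepsilon>0$. There is $(D\varphi,\eta)\in\mathcal V(O)$ with $|\varphi|\leqslant\varepsilon$ such that $w+(D\varphi,\eta)$ is everywhere within $\varepsilon$ of the segment $[w^1,w^2]$, and is within $\varepsilon$ of $\{w^1,w^2\}$ outside a set of measure at most $\varepsilon|O|$.
\end{lem}

\begin{proof}
Put $\xi=\sigma^1-\sigma^2$. Since $n\geqslant2$, there are a unit vector $e\perp\xi$ and $r\in\R$ with $z^1-z^2=re$. Take a smooth $1$-periodic function $g$ with $-t\leqslant g'\leqslant1-t$ and with $g'\in\{-t,1-t\}$ outside a small part of the period. Take $\chi\in C_c^\infty(O)$ with $0\leqslant\chi\leqslant1$ and $\chi=1$ outside a small part of $O$. Set
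\[
g_N=N^{-1}\chi\,g(Ne\cdot x),\qquad\varphi=rg_N,\qquad\eta=(e\cdot Dg_N)\xi-(\xi\cdot Dg_N)e .
\]
Then $\Div\eta=0$, and $(D\varphi,\eta)-\chi\,g'(Ne\cdot x)(w^1-w^2)\to0$ uniformly as $N\to\infty$. It suffices to take $N$ large.
\end{proof}

\begin{lem}\label{lem:ci}
Let $\K$ be compact, and let $\U\subset\OO$ be bounded open sets satisfying (i) and (ii). Let $w_0:\overline O\to\OO$ be continuous and $\varepsilon_0>0$. Then there are a Lipschitz function $\varphi$ and a bounded divergence-free field $\eta$ on $\R^n$, both vanishing outside $O$, such that $|\varphi|\leqslant\varepsilon_0$ and $w_0+(D\varphi,\eta)\in\K$ a.e.\ in $O$.
\end{lem}

\begin{proof}
\textbf{Step 1: Approximate solutions.} We claim that for every continuous $w:\overline O\to\OO$ there are $W_j=(D\varphi_j,\eta_j)\in\mathcal V(O)$ such that $w+W_j$ takes values in $\OO$ and
\begin{equation}\label{approx}
\|\varphi_j\|_\infty\to0,\qquad W_j\rightharpoonup0\ \text{ in }L^2(O),\qquad\int_O\dist(w+W_j,\K)\,dx\to0 .
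\end{equation}
Fix $\varepsilon>0$. For $x\in O$ take the segment through $w(x)$ given by (ii). Choose $\varepsilon'\leqslant\varepsilon$ such that the $3\varepsilon'$-neighborhood of the segment lies in $\OO$ and those of its endpoints lie in $\U$. On any cube in $O$ centered at $x$, of side less than $\varepsilon$, on which $|w-w(x)|<\varepsilon'$, apply Lemma \ref{lem:lam} with $\varepsilon'$. By Vitali's theorem, finitely many disjoint such cubes cover $O$ up to measure $\varepsilon|O|$. Adding the corresponding perturbations to $w$, we obtain a continuous $w':\overline O\to\OO$ which takes values in $\U$ on an open set $O'$ with $|O\setminus O'|\leqslant2\varepsilon|O|$.

Repeat the procedure in $O'$. This time use a closed subsegment of the segment in (i) which contains $w'(x)$ and has its endpoints within $\varepsilon$ of $\K$. The resulting field takes values in $\OO$, and it is within $3\varepsilon$ of $\K$ outside a set of measure at most $4\varepsilon|O|$. Each of the two perturbations is bounded by the diameter of $\OO$ and has mean zero on each of its cubes. Letting $\varepsilon\to0$ gives \eqref{approx}.

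\textbf{Step 2: Exact solutions.} Let $\mathcal X_0$ be the set of $W=(D\varphi,\eta)\in\mathcal V(O)$ such that $\|\varphi\|_\infty<\varepsilon_0$ and $w_0+W$ takes values in $\OO$. Its weak closure $\mathcal X$ in $L^2(O)$ is nonempty, compact and metrizable. The $L^2$-norm is lower semicontinuous on $\mathcal X$, so by Baire's theorem it has a point of continuity $W$.

By Step 1 and a diagonal argument, there are $W_j\in\mathcal X_0$ with $W_j\rightharpoonup W$ and $\int_O\dist(w_0+W_j,\K)\,dx\to0$. The norms converge, so the convergence is strong. Hence $w_0+W\in\K$ a.e. Finally, the $W_j$ are uniformly bounded. After extension by zero, their limit therefore has the form $(D\varphi,\eta)$ with the stated properties.
\end{proof}

\section{Proof of Theorem \ref{thm:irr}}\label{sec:8}

Assume first that $k=1$, and take $u,\sigma,E$ from Lemma \ref{lem:ex}. For $r>0$ define the linear map
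\[
T_r(z,\sigma):=\big((r^{1/p_i}z_i)_i,\ (r^{1-1/p_i}\sigma_i)_i\big).
\]
It multiplies $z\cdot\sigma$ by $r$, so it preserves compatibility. It also preserves the relation $\sigma=fA(z)$, with the same $f$. By \eqref{ex}, the states $T_{E(x)}^{-1}(Du(x),\sigma(x))$, $x\notin\Gamma$, lie in one compact subset $\mathcal C$ of $\{z\cdot\sigma>0\}$. Let $M,\K,\U,\OO$ be given by Lemma \ref{lem:hull}. For every $r$, the sets $T_r\K$, $T_r\U$, $T_r\OO$ satisfy (i) and (ii).

Each $x\notin\Gamma$ has a neighborhood in which $(Du,\sigma)\in T_{E(x)}\OO$ and $E\geqslant E(x)/2$. So we can cover almost all of $\R^n$ by disjoint open dyadic cubes $O_j$, $j\geqslant1$, with $\overline{O_j}\cap\Gamma=\emptyset$, and choose numbers $r_j>0$ such that
\[
(Du,\sigma)\in T_{r_j}\OO\quad\text{and}\quad r_j\leqslant2E\qquad\text{on }\overline{O_j}.
\]
Lemma \ref{lem:ci} gives pairs $(\varphi_j,\eta_j)$, vanishing outside $O_j$, with $|\varphi_j|\leqslant1/4$, $\Div\eta_j=0$ and
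\[
(Du+D\varphi_j,\sigma+\eta_j)\in T_{r_j}\K\qquad\text{a.e.\ in }O_j .
\]
Since $\K$ and $\OO$ are bounded, we have $|D_i\varphi_j|\leqslant cE^{1/p_i}$ and $|(\eta_j)_i|\leqslant cE^{1-1/p_i}$ in $O_j$, with $c$ independent of $j$. The cubes are disjoint and $E\in L^1_{\loc}(\R^n)$. Hence the series
\[
U:=u+\sum_j\varphi_j,\qquad\Sigma:=\sigma+\sum_j\eta_j
\]
converge in $W^{1,1}_{\loc}(\R^n)$ and $L^1_{\loc}(\R^n)$, respectively. Moreover, $P(DU)\leqslant cE$, $\Div\Sigma=0$ and $|U-u|\leqslant1/4$. In particular, $U$ is bounded and its oscillation in every neighborhood of the origin is at least $3/2$.

Define $f:=M|\Sigma|/|A(DU)|$ where $DU\neq0$, and $f:=1$ elsewhere. By the definition of $\K$, we have $1\leqslant f\leqslant M^2=:L$ and $fA(DU)=M\Sigma$ almost everywhere. Thus
\begin{equation}\label{EL}
\sum_{i=1}^nD_i\big(f(x)\,p_i|D_iU|^{p_i-2}D_iU\big)=0\qquad\text{in }\R^n .
\end{equation}

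If $k>1$, note that $\s>1$ forces $k<n$. We carry out the construction in the variables $(x_1,x_{k+1},\dots,x_n)$, for which $\s$ has the same value, and let $U$ and $f$ be independent of $x_2,\dots,x_k$. Then \eqref{EL} holds again.

In both cases, by mollification, \eqref{EL} can be tested with any compactly supported $\varphi\in W^{1,1}$ such that $P(D\varphi)$ is integrable. Since $P$ is convex, $U$ is a local minimizer of \eqref{model}.\qed

\begin{proof}[Proof of Corollary \ref{cor}]
By Theorem \ref{thm:reg}, statement 1 implies 2, and 2 clearly implies 3. Statement 1 also implies 4: in \eqref{decay}, let first $R\to\infty$ and then $r\to0$. By Theorem \ref{thm:irr}, both 3 and 4 fail when $\s>1$.
\end{proof}

\section{Directional double phase problems}\label{sec:9}

Let $1\leqslant m\leqslant n-1$ and $k=n-m$, and write $z=(z',z'')\in\R^k\times\R^m$. We consider
\begin{equation}\label{dp}
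\Psi_d(x,z):=|z|^p+a(x)|z''|^q,\qquad0\leqslant a\in C^{0,\alpha}(\Omega),\qquad1<p<q\leqslant p+\alpha,
\end{equation}
with $\alpha\in(0,1]$. With $|z|$ in place of $|z''|$, these assumptions suffice for the H\"older continuity of bounded quasi-minimizers \cite{CM2,BB}. For a directional phase one more condition is needed.

\begin{thm}\label{thm:dp}
If $1/p+m/q\leqslant1$, then every locally bounded local $Q$-minimizer for $\Psi_d$ is locally H\"older continuous. If $1/p+m/q>1$, then for $a\equiv1$ and some $Q$ there is a locally bounded, discontinuous local $Q$-minimizer for $\Psi_d$.
\end{thm}

\begin{proof}
Let $P$ have the exponent $p$ in the first $k$ variables and $q$ in the last $m$, so that $\s=1/p+m/q$.

\textbf{Step 1: Scaling.} Assume $\s\leqslant1$. Since the claim is local, we may assume that $|u|\leqslant M_0$ and that $a$ is bounded. Fix $x_0\in\Omega$. For $0<\rho\leqslant1$ and $0<M\leqslant M_0$ put
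\[
N=a(x_0)\Big(\frac M\rho\Big)^{q-p},\qquad R=\frac\rho{(1+N)^{1/p}},\qquad B(\rho,M)=x_0+(-R,R)^k\times(-\rho,\rho)^m .
\]
Suppose that $B=B(\rho,M)\Subset\Omega$ and $\osc_Bu\leqslant2M$. The function $v(x)=M^{-1}(u(x_0+(Rx',\rho x''))-\inf_Bu)$ and the function $2-v$ are local $Q$-minimizers for
\[
\tilde\Psi(x,z)=\big|\big(z',(1+N)^{-1/p}z''\big)\big|^p+\tilde a(x)|z''|^q,\qquad\tilde a(x)=\frac{a(x_0+(Rx',\rho x''))}{1+N}\Big(\frac M\rho\Big)^{q-p}.
\]
Since $R\leqslant\rho\leqslant1$ and $q\leqslant p+\alpha$,
\begin{equation}\label{atilde}
|(1+N)\tilde a-N|\leqslant c_*:=n^{\alpha/2}[a]_{0,\alpha}M_0^{q-p}\qquad\text{in }K_1 .
\end{equation}

\textbf{Step 2: The two phases.} If $N\geqslant1+2c_*$, then $1/2\leqslant\tilde a\leqslant2$ in $K_1$, and so $\tilde\Psi\geqslant P/c$. If also $1/N\leqslant s^p\leqslant1$, then
\[
\tilde\Psi\big(x,(s^{1-b_1},\dots,s^{1-b_n})\big)\leqslant c\,(s^p+1/N)\leqslant c\,s^p .
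\]
For these $s$, Lemma \ref{lem:cacc} gives \eqref{DG} for $v$ and $2-v$ with $C_0\equiv C_0(n,p,q,Q)$. Let $\delta$ be the corresponding number in Lemma \ref{lem:osc}, and put $N_0=\max\{1+2c_*,\delta^{-p}\}$. If $N\geqslant N_0$, that lemma applies to $v$.

If $N<N_0$, then by \eqref{atilde} we have $\tilde\Psi(x,z)\geqslant|z|^p/c$ and $\tilde\Psi(x,(s,\dots,s))\leqslant cs^p$ for $s\leqslant1$, where $c$ now depends also on $N_0$ and $c_*$. Hence Lemmas \ref{lem:cacc} and \ref{lem:osc} apply again, the latter with all $n$ exponents equal to $p$.

In both cases there is $\varepsilon\in(0,1/2)$, independent of $x_0$, $\rho$ and $M$, such that
\[
\osc_{\varepsilon B(\rho,M)}u\leqslant2(1-\varepsilon)M .
\]

\textbf{Step 3: Iteration.} Replacing $(\rho,M)$ by $(\varepsilon\rho,(1-\varepsilon)M)$ does not decrease $N$. Therefore $B(\varepsilon\rho,(1-\varepsilon)M)\subset\varepsilon B(\rho,M)$. Starting from $M_0$ and a small $\rho_0$, we find that the oscillation of $u$ on $B(\varepsilon^j\rho_0,(1-\varepsilon)^jM_0)$ is at most $2(1-\varepsilon)^jM_0$. This box contains the cube centered at $x_0$ with half-side $(\varepsilon^j\rho_0)^{q/p}/c$, where $c$ depends on $\|a\|_\infty$ and $M_0$. Local H\"older continuity follows.

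\textbf{Step 4: Sharpness.} Assume $\s>1$ and $a\equiv1$. Take $u,\sigma,E$ from Lemma \ref{lem:ex} in the variables $(x_1,x'')$. Extend them to be independent of $x_2,\dots,x_k$, with $\sigma_2=\dots=\sigma_k=0$. Put $\hat u=u+x_1$ and $\hat\sigma=\sigma+e_1$. Then $\Div\hat\sigma=0$. By \eqref{ex} and the inequalities $P/c\leqslant\Psi_d\leqslant c(1+P)$,
\[
\frac{1+E}c\leqslant\Psi_d(D\hat u)\leqslant c(1+E),\qquad\hat\sigma\cdot D\hat u\geqslant\frac{1+E}c,\qquad|\hat\sigma_i|\leqslant c(1+E)^{1-1/p_i}.
\]
By Lemma \ref{lem:cal}, $\hat u$ is a local $Q$-minimizer for $\Psi_d$. It is locally bounded and discontinuous at the origin.
\end{proof}

\end{document}
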